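\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Path}{\mathbf{Path}}
\newcommand{\Grid}{\mathbf{Grid}}
\newcommand{\Chk}{X_{\texttt{Check}}}
\newcommand{\mem}{\mathtt{mem}}
\newcommand{\inn}{\mathtt{in}}
\newcommand{\out}{\mathtt{out}}
\newcommand{\idle}{\mathtt{idle}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\title[Simulation of subshifts on direct products]{Simulation of subshifts by subshifts of finite type\\ on direct products of groups}
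\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ and $H$ be any two infinite finitely generated groups. We show that every effective subshift on $G$ can be obtained by projective subaction and factor from a subshift of finite type on $G\times H$. More precisely, a subshift on $G$, extended to be constant along $H$, is sofic if and only if its forbidden patterns can be enumerated from an enumeration of the word problem of $G\times H$. The case $G=\Z^d$, $H=\Z$ is the theorem of Aubrun--Sablik and Durand--Romashchenko--Shen. Earlier versions for general direct products required a third factor or a non-amenable one. As an application, we determine exactly which direct products of two infinite finitely generated groups carry a strongly aperiodic subshift of finite type.
\end{abstract}

\maketitle

\section*{Introduction}

A subshift on a group $G$ is a set of colourings of $G$ defined by forbidden patterns. It is of finite type (an SFT) when finitely many patterns suffice, sofic when it is a factor of an SFT, and effective when an algorithm can list the patterns. A simulation theorem says that effective objects become sofic once the group is enlarged. Hochman~\cite{Hoc} proved the first one, for effective actions of $\Z^d$ on Cantor sets, with two extra dimensions. For subshifts, Aubrun and Sablik~\cite{AS13} and Durand, Romashchenko and Shen~\cite{DRS} showed that one extra dimension is enough.

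Following~\cite{BaS}, we express such results through the \emph{pullback} of a subshift $\Sigma$ on $G$ to $G\times H$. This is the set $\Sigma^\uparrow$ of configurations $(g,h)\mapsto x(g)$ with $x\in\Sigma$. Let $G$ and $H$ be infinite and finitely generated, and let $\Sigma$ be effective. Then $\Sigma^\uparrow$ was known to be sofic in the following cases.
\begin{itemize}
\item $G=\Z^d$ and $H=\Z$ \cite{AS13,DRS}.
\item $G$ is recursively presented and $H$ is itself a product of two infinite groups (Barbieri~\cite{Bar}; see also~\cite{BS} for $\Z^2\rtimes G$).
\item One of the two groups is non-amenable and the other has decidable word problem (Barbieri, Sablik and Salo~\cite{BSS}; $G$ is taken recursively presented).
\end{itemize}
Some of these results also apply to non-expansive actions. To our knowledge the case of two amenable groups was open, even for $H=\Z$. Soficity of pullbacks still appears as a hypothesis in the recent work~\cite[Proposition~2.29]{BB}.

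The main result of this article, Theorem~\ref{thm.main}, removes all these assumptions and adds a converse: \emph{for any infinite finitely generated $G$ and $H$, the pullback $\Sigma^\uparrow$ is sofic if and only if $\Sigma$ is defined by a set of forbidden patterns that is enumeration reducible to the word problem of $G\times H$.} Effective subshifts always satisfy this condition. When $G$ and $H$ are recursively presented, no other subshift does. It follows that the obstruction to strongly aperiodic SFTs found by Jeandel~\cite{Jea} is the only one for direct products (Corollary~\ref{cor.aperiodic}). In particular every product of two infinite finitely generated groups with decidable word problem has such an SFT. This was known for three factors~\cite{Bar}, and for two if one is non-amenable~\cite{BSS}.

Here is the idea of the proof. As in~\cite{Jea2,Bar}, we cover both groups by bi-infinite paths, so that $G\times H$ is covered by planar grids, and we treat the paths of $H$ as time. To detect a forbidden pattern, one would like to start a token at each element of $G$ and move it along the pattern for as long as the symbols agree. But infinitely many patterns must be tested at once, and an element of $G$ can only store a bounded number of tokens. We therefore cut the paths of $G$ into blocks of length $2^{k+1}$ and give the $k$-th pattern one bit of memory per block.

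The difficulty is that a token jumps from one path to another, and one bit cannot record where it lands in its new block. We do not record this at all. A global program lists every possible sequence of landing positions, which we call an \emph{itinerary}, and runs the test once for each of them. During one run all surviving tokens have the same position in their blocks, so one bit is enough. The program is a Toeplitz-like sequence, as in~\cite{BS,Bar}, and it is enforced by the one-dimensional case of~\cite{AS13,DRS}, which we use and do not reprove. Finally, each test can be switched on or off from the other factor. This lets the construction consult the word problems.

Section~\ref{sec.subshifts} contains the definitions, the quoted results and the easy half of the theorem. Section~\ref{sec.grids} builds the grids and the programs, and each of its subsections ends with a fact recording what is needed later. The main theorem is proved in Section~\ref{sec.main}. Section~\ref{sec.consequences} gives consequences and says what remains open.

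\section{Subshifts on groups and their descriptions}\label{sec.subshifts}

\subsection{Subshifts and forbidden walks}

Let $\Gamma$ be a group with a finite symmetric generating set $S$ containing $1$. We use the same notation for a word over $S$ and the element it represents. The \emph{word problem} $\W(\Gamma)\subseteq S^*$ is the set of words representing $1$. For a finite alphabet $\A$, the group acts on $\A^\Gamma$ by $(\gamma x)(g)=x(\gamma^{-1}g)$. A \emph{subshift} is a closed invariant subset of $\A^\Gamma$. A \emph{factor} is the image under a continuous equivariant map.

\begin{definition}
A \emph{walk} is a non-empty word $w=(s_1,a_1)\cdots(s_m,a_m)$ over $S\times\A$. It \emph{appears} in $x\in\A^\Gamma$ at $g$ if $x(gs_1\cdots s_t)=a_t$ for $1\le t\le m$. For a set $F$ of walks, $X_F$ is the subshift of configurations in which no walk of $F$ appears. It is \emph{of finite type} if $F$ can be chosen finite, and \emph{effective} if $F$ can be chosen recursively enumerable.
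\end{definition}

Walks are only a convenient normal form. Call \emph{test} a pair $(V,P)$, where $V\subseteq S^*$ is finite and $P\subseteq\A^V$, and say that it holds in $x$ at $g$ if $(x(gv))_{v\in V}\in P$. From a test one computes a finite set of walks such that the test holds at $g$ exactly when one of them appears at $g$. Indeed, if $V=\{v_1,\dots,v_n\}$, the word $1v_1v_1^{-1}\cdots v_nv_n^{-1}$ visits every $v_i$, and it suffices to list its labellings whose values at these visits lie in $P$. So our effective subshifts are those defined by recursively enumerable sets of pattern codings~\cite{ABS}, and the definitions do not depend on $S$.

A set $F$ is \emph{enumeration reducible} to a set $W$, written $F\le_e W$, if there is a recursively enumerable set $R$ of pairs $(w,D)$, with $D$ finite, such that
\[
w\in F\iff \text{there is }(w,D)\in R\text{ with }D\subseteq W .
\]
This relation is transitive. It was applied to subshifts in~\cite{AS09,Jea}.

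\begin{definition}
A subshift is \emph{$W$-effective} if it equals $X_F$ for some $F\le_e W$.
\end{definition}

Effective subshifts are $W$-effective for every $W$. The converse holds when $W$ is recursively enumerable.

\subsection{Operations on subshifts}

Sofic subshifts are stable under products, under factors and under the addition of finitely many forbidden patterns. Every sofic subshift is a letter-to-letter image of an SFT. We use these standard properties freely.

From now on $G$ and $H$ are infinite groups with finite symmetric generating sets $S_G$ and $S_H$ containing $1$. We generate $G\times H$ by $S_G\times S_H$. A configuration on $G$ is identified with its pullback to $G\times H$, and likewise for $H$. Being constant along one factor is a condition of finite type.

For a subshift $Y\subseteq\B^{G\times H}$ and a finite set $E\subseteq H$, the restrictions of elements of $Y$ to $G\times E$ form a subshift $Y_E\subseteq(\B^E)^G$. When $E=\{1\}$ it is the \emph{projective subaction} of $Y$ on $G$. The next statement is the usual compactness argument (compare~\cite{Jea}).

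\begin{proposition}\label{prop.necessary}
If $Y$ is an SFT on $G\times H$, every subshift $\Sigma$ that is a factor of some $Y_E$ is $\W(G\times H)$-effective.
\end{proposition}

\begin{proof}
An element of $Y$ is the same thing as a map $y:(S_G\times S_H)^*\to\B$ such that
\begin{enumerate}
\item[(i)] $y(v)=y(v')$ whenever $v^{-1}v'\in\W(G\times H)$;
\item[(ii)] none of the finitely many walks defining $Y$ appears at any word.
\end{enumerate}
The factor map is given by a local rule. Hence, for a walk $w$ on $G$, the condition
\begin{enumerate}
\item[(iii)] $w$ appears at $1$ in the image of $y$
\end{enumerate}
involves finitely many values of $y$ and is computable from $w$.

Let $F$ be the set of walks that appear in no element of $\Sigma$, so that $\Sigma=X_F$. Then $w\in F$ if and only if (i)--(iii) have no solution. By compactness this happens if and only if finitely many instances of these conditions have no solution. Let $R$ be the set of pairs $(w,D)$ for which some finite set of instances has no solution, where (i) is used only for $v^{-1}v'\in D$. This set is recursively enumerable and witnesses $F\le_e\W(G\times H)$.
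\end{proof}

\subsection{Three known results}

\begin{theorem}[\cite{AS13,DRS}]\label{thm.AS}
If $K\subseteq\C^\Z$ is an effective subshift, then $\{(i,j)\mapsto\kappa_j:\kappa\in K\}$ is a sofic subshift of $\C^{\Z^2}$.
\end{theorem}

A substitution $\varsigma$ of size $p\times q$ sends each letter to a $p\times q$ rectangle of letters. Let $X_\varsigma$ be the set of configurations of $\Z^2$ each finite pattern of which occurs in some $\varsigma^n(\alpha)$, with $\alpha$ a letter.

\begin{theorem}[\cite{Moz}]\label{thm.Mozes}
If $p,q\ge2$, the subshift $X_\varsigma$ is sofic.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{Sew}}]\label{thm.Seward}
Every infinite finitely generated group has a permutation $T$ without periodic points such that $g^{-1}T(g)$ takes finitely many values.
\end{theorem}

We enlarge $S_G$ and $S_H$ once and for all so that they contain these values.

\section{Grids, addresses and programs}\label{sec.grids}

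\subsection{Planar grids in a direct product}

This construction comes from~\cite{Jea2,Bar}. Let $\Path_G$ be the set of $\tau=(\tau^+,\tau^-)\in(S_G\times S_G)^G$ such that the maps $g\mapsto g\tau^+(g)$ and $g\mapsto g\tau^-(g)$ are inverse to each other. It is an SFT. We write $T$ for the first map, and call $\tau$ \emph{free} if $T$ has no periodic point. In the same way $\upsilon\in\Path_H$ defines a permutation $U$ of $H$. Free $\tau$ and $\upsilon$ exist by Theorem~\ref{thm.Seward}.

Given $\tau$ and $\upsilon$, the \emph{grid at $(g,h)$} of a configuration $z$ on $G\times H$ is the planar configuration
\[
(i,j)\longmapsto z(T^ig,U^jh).
\]

\begin{fact}\label{fact.grid}
For every sofic subshift $Z$ on $\Z^2$ there is a sofic subshift $\Grid(Z)$ on $G\times H$, made of triples $(\tau,\upsilon,z)$ with $\tau\in\Path_G$ and $\upsilon\in\Path_H$, with the following properties.
\begin{enumerate}
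\item If $(\tau,\upsilon,z)\in\Grid(Z)$, then all grids of $z$ lie in $Z$.
\item If $\tau,\upsilon$ are free and all grids of $z$ lie in $Z$, then $(\tau,\upsilon,z)\in\Grid(Z)$.
\end{enumerate}
\end{fact}

\begin{proof}
Write $Z$ as a letter-to-letter image of an SFT $\widehat Z$. The triples $(\tau,\upsilon,\hat z)$ such that all grids of $\hat z$ lie in $\widehat Z$ form an SFT, because a bounded window of the grid at $(g,h)$ is read in a bounded neighbourhood of $(g,h)$. Let $\Grid(Z)$ be its image. Then (1) is clear. In (2), the orbits of $(T,U)$ partition $G\times H$ into copies of $\Z^2$, and we lift $z$ on each copy separately.
\end{proof}

\subsection{A substitution that marks columns}\label{subsec.marks}

Columns and rows will have addresses in the ring $\Z_2$ of $2$-adic integers. Row addresses are written in base $8$:
\[
\eta=\sum_{n\ge0}d_n8^n,\qquad d_n=4e_n+2b_n+b'_n,\qquad e_n,b_n,b'_n\in\{0,1\}.
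\]
For $\eta\neq0$, let $\lambda(\eta)$ be the first non-zero digit $d_n$. The \emph{level} of $\eta$ is the least $k$ with $e_k=1$, and is infinite if there is none. Put $N_k=2^{k+1}$. If $\eta$ has finite level $k$, define the residues
\[
r(\eta)=\sum_{n\le k}b_n2^n,\qquad r'(\eta)=\sum_{n\le k}b'_n2^n\qquad\text{in }\Z/N_k\Z .
\]
The addresses with a given level $k$ and given residues $r,r'$ form exactly one class modulo $8^{k+1}$.

Let $\D=\{0,1\}^3\times\{1,\dots,7\}$. A cell with letter $(m_1,m_2,m_3,\theta)$ is called a \emph{home} if $m_1=1$, a \emph{source} if $m_2=1$ and a \emph{target} if $m_3=1$. We define a substitution $\varsigma$ of size $2\times 8$. The letter of $\varsigma(m_1,m_2,m_3,\theta)$ in column $a\in\{0,1\}$ and row $d=4e+2b+b'$ is
\[
\bigl([a=e]\max(e,m_1),\ [a=b]\max(e,m_2),\ [a=b']\max(e,m_3),\ \theta'\bigr).
\]
Here $[\,\cdot\,]\in\{0,1\}$ is the truth value, and $\theta'=d$ if $d\ne0$, while $\theta'=\theta$ if $d=0$.

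\begin{definition}
A configuration $z\in\D^{\Z^2}$ has \emph{address} $(\xi,\eta)\in\Z_2\times\Z_2$ if the following hold for all $(i,j)$.
\begin{enumerate}
\item[(A1)] If $\eta+j$ has finite level $k$, then $(i,j)$ is a home, a source or a target exactly when $\xi+i$ is congruent modulo $N_k$ to $2^k$, to $r(\eta+j)$ or to $r'(\eta+j)$ respectively.
\item[(A2)] If $\eta+j$ has infinite level and $(i,j)$ is a home, then $\xi+i=0$.
\item[(A3)] If $\eta+j\ne0$, the last coordinate of $z(i,j)$ is $\lambda(\eta+j)$.
\end{enumerate}
\end{definition}

In particular, a column whose address has $2$-adic valuation $k<\infty$ has homes in the rows of level $k$ and in no other row.

\begin{example}
A row whose address has digits $d_0=3$ and $d_1=6$ has level $1$. Its homes, sources and targets lie in the columns with address $2$, $3$ and $1$ modulo $4$ respectively.
\end{example}

\begin{fact}\label{fact.address}
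\begin{enumerate}
\item Every $z\in X_\varsigma$ has an address.
\item If $\xi,\eta\notin\Z$ and every $\eta+j$ has finite level, the unique configuration with address $(\xi,\eta)$ lies in $X_\varsigma$.
\item Given a sequence $(\theta_j)_{j\in\Z}$, there is at most one $\eta$ such that $\theta_j=\lambda(\eta+j)$ whenever $\eta+j\ne0$.
\end{enumerate}
\end{fact}

\begin{proof}
The letter of $\varsigma^n(\alpha)$ at $(2i'+a,8j'+d)$ is obtained by substituting the letter of $\varsigma^{n-1}(\alpha)$ at $(i',j')$ and reading position $(a,d)$. Induction on $n$ gives the following description of the cell $(i,j)$ of $\varsigma^n(\alpha)$, for $0\le i<2^n$ and $0\le j<8^n$.
\begin{itemize}
\item If $j$ has level $k<n$, the cell is a home, a source or a target exactly when the binary digits of $i$ of index $0,\dots,k$ agree with the corresponding digits $e$, $b$ or $b'$ of $j$.
\item Otherwise the cell can be a home only if $i=0$.
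\item If $j\ne0$, the last coordinate is $\lambda(j)$.
\end{itemize}

(1) Let $P_n$ be the set of $(\xi,\eta)$ such that $z$ is a union of rectangles of the form $\varsigma^n(\alpha)$, with lower left corners at the points where $\xi+i\equiv0 \bmod 2^n$ and $\eta+j\equiv0\bmod 8^n$. These sets are closed and decreasing. Every large central square of $z$ occurs in some $\varsigma^m(\alpha)$ with $m\ge n$, so it is cut in this way for one of finitely many phases. Some phase works for arbitrarily large squares, hence $P_n\ne\emptyset$. By the description above, any point of $\bigcap_nP_n$ is an address.

(2) Fix $L$. Since $\xi,\eta\notin\Z$, for large $n$ the square $(\xi\bmod 2^n,\eta\bmod8^n)+[-L,L]^2$ is contained in $[0,2^n)\times[0,8^n)$. For large $n$ all its rows also have level less than $n$. The pattern of any $\varsigma^n(\alpha)$ on this square is then the pattern of our configuration on $[-L,L]^2$.

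(3) If $\eta'\neq\eta$, then $\eta'-\eta\equiv c\,8^n \bmod 8^{n+1}$ for some $n$ and some $c\in\{1,\dots,7\}$. Choose $d\in\{1,\dots,7\}$ with $c+d\ne8$, and $j$ with $\eta+j\equiv d\,8^n\bmod 8^{n+1}$. Then $\lambda(\eta+j)=d$, whereas $\lambda(\eta'+j)=(c+d)\bmod 8\ne d$.
\end{proof}

\subsection{Itineraries and programs}\label{subsec.programs}

Fix an alphabet $\A$. The set of \emph{instructions} and the \emph{control alphabet} are
\[
\I=\{\idle\}\cup(S_G\times\A\times\{0,1\}^2),\qquad \C=\{1,\dots,7\}\times\I .
\]
Let $k\in\N$ and let $w=(s_1,a_1)\cdots(s_m,a_m)$ be a walk on $G$. An \emph{itinerary} is a tuple $\rho=(r_0,\dots,r_m)\in(\Z/N_k\Z)^{m+1}$. A \emph{step} is a pair $(\rho,t)$ with $1\le t\le m$, and its instruction is
\[
(s_t,\ a_t,\ [t=1],\ [t=m]).
\]
Number the steps from $0$ in lexicographic order, so that the $m$ steps of each itinerary are consecutive. Let $\ell\geq1$ be least such that there are at most $8^\ell$ steps.

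The \emph{page} of an address $\eta$ of level $k$ is the integer $\sum_{n=0}^{\ell-1}d_{k+1+n}8^n$. We say that $\eta$ \emph{carries} the step $(\rho,t)$ if its page is the number of this step, $r(\eta)=r_{t-1}$ and $r'(\eta)=r_t$. Let $I_{k,w}(\eta)$ be the instruction of the step carried by $\eta$, or $\idle$ if it carries none. This depends only on $\eta$ modulo $8^{k+\ell+1}$.

\begin{definition}
Let $K_{k,w}\subseteq\C^\Z$ be the set of sequences $(\theta_j,\iota_j)_{j\in\Z}$ for which there is $\eta\in\Z_2$ such that
\[
\theta_j=\lambda(\eta+j)\ \text{ whenever }\eta+j\ne0,\qquad
\iota_j=I_{k,w}(\eta+j)\ \text{ whenever $\eta+j$ has level }k .
\]
\end{definition}

Nothing is required of the instructions in rows of other levels.

\begin{fact}\label{fact.program}
\begin{enumerate}
\item For every $\eta$, as $j$ increases, those addresses $\eta+j$ of level $k$ that carry a step run cyclically through all the steps, in order.
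\item $K_{k,w}$ is a subshift, and a set of forbidden words for it can be enumerated uniformly in $(k,w)$.
\end{enumerate}
\end{fact}

\begin{proof}
(1) Cut $\eta+\Z$ into runs of $8^{k+1}$ consecutive addresses, each starting at a multiple of $8^{k+1}$. The digits $d_{k+1},\dots,d_{k+\ell}$ are constant on a run, and the integer they form increases by $1$ modulo $8^\ell$ from one run to the next. Each run contains exactly one address of level $k$ with prescribed $r$ and $r'$.

(2) For $n>k+\ell$, call a finite word \emph{$n$-consistent} if some residue $\eta$ modulo $8^n$ satisfies the two conditions at all its positions, with $\eta+j\ne0$ understood modulo $8^n$. This is decidable. Forbid the words that fail to be $n$-consistent for some such $n$. Elements of $K_{k,w}$ avoid these words. Conversely, suppose that a sequence avoids them. The sets of $\eta\in\Z_2$ witnessing $n$-consistency on $[-n,n]$ are then non-empty, closed and decreasing. A point of their intersection shows that the sequence is in $K_{k,w}$.
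\end{proof}

\section{Proof of the main theorem}\label{sec.main}

\begin{theorem}\label{thm.main}
Let $G$ and $H$ be infinite finitely generated groups and let $\Sigma\subseteq\A^G$ be a subshift. The following are equivalent.
\begin{enumerate}
\item $\Sigma$ is $\W(G\times H)$-effective.
\item The pullback $\Sigma^\uparrow$ is a sofic subshift on $G\times H$.
\item $\Sigma$ is a factor of the projective subaction on $G$ of an SFT on $G\times H$.
\end{enumerate}
In particular (2) and (3) hold for every effective subshift $\Sigma$.
\end{theorem}

If $\Sigma^\uparrow$ is a letter-to-letter image of an SFT, restricting to $G\times\{1\}$ gives (3). Proposition~\ref{prop.necessary} shows that (3) implies (1). It remains to deduce (2) from (1). We first build a sofic subshift $\Chk$ that executes programs. It depends on $\A$ but not on $\Sigma$.

\subsection{The four layers}

A configuration of $\Chk$ consists of the following layers on $G\times H$.
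\begin{itemize}
\item Layer 1 is a configuration $x\in\A^G$.
\item Layer 2 is a triple $(\tau,\upsilon,z)\in\Grid(X_\varsigma)$. It defines $T$, $U$ and the homes, sources and targets.
\item Layer 3 is a control $c=(\theta,\iota)\in\C^H$.
\item Layer 4 holds three bits $\mem(g,h)$, $\inn(g,h)$ and $\out(g,h)$ in each cell.
\end{itemize}
We impose the following rules at every $(g,h)$.
\begin{description}
\item[Sync] The last coordinate of $z(g,h)$ is $\theta(h)$.
\item[Bus] If $(g,h)$ is not a home, then $\inn(g,h)=\inn(T^{-1}g,h)$ and $\out(g,h)=\out(T^{-1}g,h)$.
\item[Store] If $(g,h)$ is a home and $\iota(h)\ne\idle$, then $\out(g,h)=\mem(g,h)$ and $\mem(g,Uh)=\inn(g,h)$. Otherwise $\mem(g,Uh)=\mem(g,h)$.
\item[Move] Suppose that $\iota(h)=(s,a,f,l)$, that $(g,h)$ is a source, that $(gs,h)$ is a target, that $x(gs)=a$, and that $f=1$ or $\out(g,h)=1$. Then $\inn(gs,h)=1$ and $l=0$.
\end{description}
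The last rule pushes a token across an edge of $G$, and forbids it to survive the last step of an itinerary. All four rules are local, so $\Chk$ is sofic by Theorem~\ref{thm.Mozes} and Fact~\ref{fact.grid}. For $h\in H$ we write $c[h]=(c(U^jh))_{j\in\Z}\in\C^\Z$.

\subsection{Detection of a forbidden walk}

\begin{proposition}\label{prop.sound}
Consider a configuration of $\Chk$. If $c[h]\in K_{k,w}$ for some $h\in H$, then $w$ does not appear in $x$.
\end{proposition}

\begin{proof}
Let $\eta$ witness $c[h]\in K_{k,w}$, and put $h_j=U^jh$. Suppose that $w=(s_1,a_1)\cdots(s_m,a_m)$ appears at $g_0$, and put $g_t=g_0s_1\cdots s_t$.

By Facts~\ref{fact.grid}(1) and~\ref{fact.address}(1), the grid of $z$ at $(g_t,h)$ has an address $(\xi_t,\eta_t)$. By \textbf{Sync}, (A3) and Fact~\ref{fact.address}(3), we have $\eta_t=\eta$ for every $t$. Consider the itinerary
\[
\rho=(\xi_0\bmod N_k,\ \dots,\ \xi_m\bmod N_k).
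\]
By Fact~\ref{fact.program}(1) there are $j_1<\dots<j_m$ such that $\eta+j_t$ has level $k$ and carries $(\rho,t)$, and such that all other rows of level $k$ between $j_1$ and $j_m$ are idle. By (A1), the cell $(g_{t-1},h_{j_t})$ is a source and $(g_t,h_{j_t})$ is a target. Moreover $x(g_t)=a_t$.

We show by induction on $t$ that the hypotheses of \textbf{Move} hold at $(g_{t-1},h_{j_t})$. For $t=1$ they hold because $f=1$. Assume that they hold for some $t<m$, so that $\inn(g_t,h_{j_t})=1$. Let $n\in[0,N_k)$ satisfy $\xi_t-n\equiv2^k\bmod N_k$, and put $g^*=T^{-n}g_t$. In each row $h_j$ of level $k$, the cell above $g^*$ is a home and those above $Tg^*,\dots,T^ng^*=g_t$ are not. By \textbf{Bus} we get $\inn(g^*,h_{j_t})=1$. By \textbf{Store} we get $\mem(g^*,h_{j_t+1})=1$.

Now let $j_t<j<j_{t+1}$. If $\eta+j$ has level $k$, then $\iota(h_j)=\idle$. Otherwise $(g^*,h_j)$ is not a home, by (A1) and (A2), since $\xi_t-n$ has valuation $k$. In both cases \textbf{Store} leaves the memory unchanged. Thus $\mem(g^*,h_{j_{t+1}})=1$. Applying \textbf{Store} and then \textbf{Bus} in this row gives $\out(g_t,h_{j_{t+1}})=1$, which completes the induction.

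For $t=m$ the instruction has $l=1$, and \textbf{Move} is violated.
\end{proof}

\subsection{Filling in the layers}

\begin{proposition}\label{prop.complete}
Let $(w_k)_{k\in\N}$ be a sequence of walks on $G$, let $x\in\A^G$, and let $J$ be the set of $k$ such that $w_k$ does not appear in $x$. There is a configuration of $\Chk$ with first layer $x$ and with $\tau,\upsilon$ free, such that $c[h]\in K_{k,w_k}$ for all $h\in H$ and $k\in J$.
\end{proposition}

\begin{proof}
\emph{Layers 2 and 3.} Take $\tau$ and $\upsilon$ free. Choose $\xi:G\to\Z_2$ with $\xi(Tg)=\xi(g)+1$, taking the value $\sum_n4^n$ at one point of each orbit. Choose $\eta:H\to\Z_2$ with $\eta(Uh)=\eta(h)+1$, taking the value $\sum_n4\cdot8^n$ at one point of each orbit. No value of $\xi$ or $\eta$ is an integer. The digits of $\eta(h)$ are eventually equal to $4$, so $\eta(h)$ has finite level, which we call the level of $h$.

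Let $z$ be the configuration whose grid at $(g,h)$ has address $(\xi(g),\eta(h))$. Then $(\tau,\upsilon,z)\in\Grid(X_\varsigma)$ by Facts~\ref{fact.address}(2) and~\ref{fact.grid}(2). Put $\theta(h)=\lambda(\eta(h))$. For $h$ of level $k$, put $\iota(h)=I_{k,w_k}(\eta(h))$ if $k\in J$, and $\iota(h)=\idle$ otherwise. Then \textbf{Sync} holds, and $c[h]\in K_{k,w_k}$ for all $h$ and all $k\in J$.

\emph{Layer 4.} Call \emph{rank} of $g$ the valuation of $\xi(g)$. The cell $(g,h)$ is a home exactly when the rank of $g$ equals the level of $h$. A \emph{$k$-block} is a set $\{g,Tg,\dots,T^{N_k-1}g\}$ with $g$ of rank $k$. The $k$-blocks partition $G$, and $\xi\bmod N_k$ is injective on each of them.

Let $k\in J$, write $w_k=(s_1,a_1)\cdots(s_m,a_m)$, and let $(\rho,t)$ be a step with $\rho=(r_0,\dots,r_m)$. Define $V(\rho,t)$ as the set of elements $gs_1\cdots s_t$, where $g\in G$ satisfies
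\[
\xi(gs_1\cdots s_n)\equiv r_n \bmod N_k\quad(0\le n\le t),\qquad x(gs_1\cdots s_n)=a_n\quad(1\le n\le t).
\]
These are the positions of the surviving tokens. Since $k\in J$, the set $V(\rho,m)$ is empty. We define the three bits in the following order.
\begin{itemize}
\item In idle rows, $\inn=\out=0$.
\item If $h$ has level $k\in J$ and $\eta(h)$ carries $(\rho,t)$, then $\inn(g,h)=1$ exactly when the $k$-block of $g$ meets $V(\rho,t)$.
\item If $g$ has rank $k\in J$, then $\mem(g,h)=\inn(g,U^{-n}h)$, where $n\ge1$ is least such that $U^{-n}h$ has level $k$ and is not idle. If the rank of $g$ is not in $J$, then $\mem(g,h)=0$.
\item If $h$ has level $k$ and is not idle, then $\out(g,h)=\mem(g^*,h)$, where $g^*$ is the element of rank $k$ in the $k$-block of $g$.
\end{itemize}
The rules \textbf{Bus} and \textbf{Store} hold by construction.

Suppose that the hypotheses of \textbf{Move} hold at $(g,h)$, where $h$ has level $k$ and $\eta(h)$ carries $(\rho,t)$. Then $\xi(g)\equiv r_{t-1}$ and $\xi(gs_t)\equiv r_t$ modulo $N_k$, and $x(gs_t)=a_t$. If $t=1$, this says that $gs_1\in V(\rho,1)$. If $t>1$, then $\out(g,h)=1$. The previous non-idle row of level $k$ carries $(\rho,t-1)$ by Fact~\ref{fact.program}(1), so the $k$-block of $g$ meets $V(\rho,t-1)$. All elements of this set have residue $r_{t-1}$, and $g$ is the only element of its block with that residue. Hence $g\in V(\rho,t-1)$, and so $gs_t\in V(\rho,t)$.

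In both cases $\inn(gs_t,h)=1$. Also $V(\rho,t)\ne\emptyset$ forces $t<m$, that is, $l=0$. So \textbf{Move} holds.
\end{proof}

\subsection{The final construction for effective subshifts}

\begin{proposition}\label{prop.effective}
If $\Sigma\subseteq\A^G$ is effective, then $\Sigma^\uparrow$ is sofic.
\end{proposition}

\begin{proof}
The full shift pulls back to an SFT, so we may assume that $\Sigma$ is defined by a computable sequence of forbidden walks $(w_k)_{k\in\N}$. The subshift $K=\bigcap_kK_{k,w_k}$ is effective by Fact~\ref{fact.program}(2). By Theorem~\ref{thm.AS}, the planar subshift $Z=\{(i,j)\mapsto\kappa_j:\kappa\in K\}$ is sofic. Let $X_{\texttt{Final}}$ be the set of configurations of $\Chk$ with $(\tau,\upsilon,c)\in\Grid(Z)$. It is obtained from a product of two sofic subshifts by requiring some layers to coincide, so it is sofic. We compare its projection on layer 1 with $\Sigma^\uparrow$.

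\emph{The projection is contained in $\Sigma^\uparrow$.} By Fact~\ref{fact.grid}(1), we have $c[h]\in K$ for every $h$. By Proposition~\ref{prop.sound}, no $w_k$ appears in $x$.

\emph{The projection contains $\Sigma^\uparrow$.} For $x\in\Sigma$, Proposition~\ref{prop.complete} applies with $J=\N$. It gives a configuration with $\tau,\upsilon$ free and all grids of $c$ in $Z$. By Fact~\ref{fact.grid}(2), this configuration lies in $X_{\texttt{Final}}$.
\end{proof}

\subsection{Constraints shared by the two factors}

Since the control is a configuration on $H$, Proposition~\ref{prop.effective} can be applied to it with the two groups exchanged. This allows events on $H$ to switch on tests on $G$.

\begin{proposition}\label{prop.joint}
Let $\mathcal F$ be a recursively enumerable set of pairs $(w,w')$, where $w$ is a walk on $G$ over $\A$ and $w'$ is a walk on $H$ over $\B$. Let $\Omega$ be the set of $(x,y)\in\A^G\times\B^H$ for which there is no $(w,w')\in\mathcal F$ with $w$ appearing in $x$ and $w'$ appearing in $y$. Then $\Omega$, viewed as a subshift of $(\A\times\B)^{G\times H}$, is sofic.
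\end{proposition}

\begin{proof}
If $\mathcal F$ is empty, $\Omega$ is an SFT. Otherwise enumerate $\mathcal F$ as a computable sequence $(w_k,w'_k)_{k\in\N}$. Let $\Theta$ be the set of triples $(y,\upsilon,c)\in\B^H\times\Path_H\times\C^H$ such that, for all $k$ and $h$,
\[
w'_k\text{ appears in $y$ at }h\ \Longrightarrow\ c[h]\in K_{k,w_k}.
\]
This is an effective subshift on $H$. Indeed, for each $k$, each forbidden word $\kappa$ of $K_{k,w_k}$ and each $j\in\Z$, we must exclude that $w'_k$ appears at $h$ while $\kappa$ occurs in $c[h]$ at position $j$. This condition is a test, computable from $(k,\kappa,j)$, since $c[h]$ is read by following the labels of $\upsilon$ from $h$.

By Proposition~\ref{prop.effective}, the pullback of $\Theta$ to $G\times H$ is sofic. Take its product with $\Chk$, require the two copies of $(\upsilon,c)$ to coincide, and project on $(x,y)$. The result is sofic, and we claim that it is $\Omega$.

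If $w'_k$ appears in $y$ at $h$, then $c[h]\in K_{k,w_k}$, so $w_k$ does not appear in $x$ by Proposition~\ref{prop.sound}. Conversely, let $(x,y)\in\Omega$ and take the configuration given by Proposition~\ref{prop.complete}. Whenever $w'_k$ appears in $y$ we have $k\in J$. Hence $(y,\upsilon,c)\in\Theta$.
\end{proof}

\subsection{Reading the word problem}

Let $\Gamma$ be an infinite group with a finite generating set $S$ as in Section~\ref{sec.subshifts}, and let $D\subseteq S^*$ be finite. A configuration $y$ \emph{confirms $D$ at $g$} if
\[
y(guv)=y(gv)\qquad\text{for all $u\in D$ and all words $v$ with }|v|\le|u| .
\]
This is a test, computable from $D$. If $D\subseteq\W(\Gamma)$, every configuration confirms $D$ everywhere. The next fact provides a configuration that makes no false confirmation. It is a variant of the construction of aperiodic colourings by Aubrun, Barbieri and Thomass\'e~\cite{ABT}.

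\begin{fact}\label{fact.colouring}
There are a finite alphabet $\B_\Gamma$ and a configuration $y_\Gamma\in\B_\Gamma^\Gamma$ that confirms a set $D$ somewhere only if $D\subseteq\W(\Gamma)$.
\end{fact}

\begin{proof}
We use the Lov\'asz local lemma~\cite[Lemma 5.1.1]{AlSp}. It states that finitely many events can be avoided simultaneously if they have weights $p(E)\in[0,1)$ with $\Pr(E)\le p(E)\prod_{E'}(1-p(E'))$, the product being over the neighbours of $E$ in a dependency graph.

Let $q=|S|$, take $|\B_\Gamma|\ge(4qe^4)^2$, and colour $\Gamma$ uniformly and independently. Choose $v_n\in\Gamma$ of length $n$ for each $n\ge1$. For $g\in\Gamma$ and a word $u\notin\W(\Gamma)$ of length $n$, let $E(u,g)$ be the event that $y(guv_i)=y(gv_i)$ for $1\le i\le n$. These equalities define a graph on at least $n$ sites, in which every component has at least two sites. Therefore
\[
\Pr(E(u,g))\le|\B_\Gamma|^{-n/2}\le(4q)^{-n}e^{-4n}.
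\]
Give this event the weight $(4q)^{-n}$. It involves at most $2n$ sites, and each site is involved in at most $2mq^m$ events whose word has length $m$. Since $1-p\ge e^{-2p}$ for $0\le p\le1/2$, the product over its neighbours is at least
\[
\exp\Bigl(-2\sum_{m\ge1}4nm\,q^m(4q)^{-m}\Bigr)=e^{-32n/9}\ge e^{-4n}.
\]
So every finite family of these events can be avoided. By compactness some colouring avoids them all, and we take it as $y_\Gamma$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm.main}]
Let $\Sigma=X_F$, where $F\le_e\W(G\times H)$ is witnessed by $R$. A finite set $D$ of words over $S_G\times S_H$ projects to sets of words $D_G$ and $D_H$. We have $D\subseteq\W(G\times H)$ exactly when $D_G\subseteq\W(G)$ and $D_H\subseteq\W(H)$.

Let $\Omega$ be the set of pairs $((x,y),y')\in(\A\times\B_G)^G\times\B_H^H$ for which there is no $(w,D)\in R$ satisfying both of the following:
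\begin{itemize}
\item at some $g\in G$, the walk $w$ appears in $x$ and $y$ confirms $D_G$;
\item at some $h\in H$, the configuration $y'$ confirms $D_H$.
\end{itemize}
After converting these tests into walks, Proposition~\ref{prop.joint} shows that $\Omega$ is sofic.

Let $((x,y),y')\in\Omega$ and $w\in F$. There is $(w,D)\in R$ with $D\subseteq\W(G\times H)$. Then $D_G$ and $D_H$ are confirmed everywhere, so $w$ does not appear in $x$. Thus $x\in\Sigma$.

Conversely, let $x\in\Sigma$. If some $(w,D)\in R$ satisfied both conditions for $((x,y_G),y_H)$, then Fact~\ref{fact.colouring} would give $D\subseteq\W(G\times H)$. So $w$ would belong to $F$ and appear in $x$, which is impossible. Hence $((x,y_G),y_H)\in\Omega$. This shows that $\Sigma^\uparrow$ is a factor of $\Omega$.
\end{proof}

\section{Aperiodicity, actions and other extensions}\label{sec.consequences}

\subsection{Strongly aperiodic subshifts of finite type}

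A subshift is \emph{strongly aperiodic} if it is non-empty and the group acts freely on it. Jeandel~\cite{Jea} proved that if a finitely generated group $\Gamma$ has a strongly aperiodic SFT, then $\W(\Gamma)^c\le_e\W(\Gamma)$. For direct products the converse holds.

\begin{corollary}\label{cor.aperiodic}
Let $G$ and $H$ be infinite finitely generated groups. Then $G\times H$ has a strongly aperiodic SFT if and only if $\W(G\times H)^c\le_e\W(G\times H)$. This is the case whenever each of $G$ and $H$ has decidable word problem or is simple.
\end{corollary}

\begin{proof}
Assume the reducibility. Let $\Sigma_G\subseteq\B_G^G$ be the set of configurations that confirm $\{u\}$ nowhere, for every $u\notin\W(G)$. It contains $y_G$. It is $\W(G)^c$-effective, and $\W(G)^c\le_e\W(G\times H)^c\le_e\W(G\times H)$. So it is $\W(G\times H)$-effective. If $u^{-1}$ fixes $y\in\Sigma_G$, then $y$ confirms $\{u\}$ at $1$, and so $u\in\W(G)$. Hence $G$ acts freely on $\Sigma_G$.

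Define $\Sigma_H$ in the same way. By Theorem~\ref{thm.main}, both pullbacks are factors of SFTs on $G\times H$. The product of these two SFTs is non-empty, and an element fixing one of its points has both coordinates trivial.

For the last sentence, it suffices that $\W(G)^c\le_e\W(G)$, and likewise for $H$. This is clear when the word problem is decidable. If $G$ is simple, fix $a\ne1$. Then $u\ne1$ exactly when $a$ is equal in $G$ to a product of conjugates of $u^{\pm1}$, which gives the reduction.
\end{proof}

\subsection{Actions that are not subshifts}

The results of~\cite{Hoc,Bar} simulate all effective actions on Cantor sets. When $H$ has more than one end, for instance when $H=\Z$, Theorem~\ref{thm.main} already accounts for every action that can be simulated. The proof cuts and pastes along ends, in the spirit of~\cite{Coh}.

\begin{corollary}\label{cor.actions}
Let $G$ and $H$ be infinite and finitely generated, and suppose that $H$ has more than one end. Let $G$ act by homeomorphisms on a compact metric space $M$, and let $H$ act trivially on $M$. Then $M$ is a factor of an SFT on $G\times H$ if and only if it is a factor of a $\W(G\times H)$-effective subshift on $G$.
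\end{corollary}

\begin{proof}
One direction follows from Theorem~\ref{thm.main}. For the other, let $\varphi:Y\to M$ be a factor map from an SFT. After recoding, we may assume that the rules of $Y$ only involve pairs of neighbouring cells. Choose a partition $H=C\sqcup E\sqcup C'$ with $E$ finite, with $C$ and $C'$ infinite, and with no edge between $C$ and $C'$.

Suppose that $y,y'\in Y$ agree on $G\times E$. The configuration $y''$ equal to $y$ on $G\times(C\cup E)$ and to $y'$ on $G\times C'$ lies in $Y$. Take $h_n\in C$ tending to infinity. Then $h_n^{-1}y''$ and $h_n^{-1}y$ agree on larger and larger balls. Since $\varphi$ is uniformly continuous and $H$-invariant, we get $\varphi(y'')=\varphi(y)$. In the same way $\varphi(y'')=\varphi(y')$. So $\varphi$ induces a factor map $Y_E\to M$, and Proposition~\ref{prop.necessary} applies to $Y_E$.
\end{proof}

\subsection{Beyond direct products}

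The result passes to every extension that contains a suitable direct product.

\begin{corollary}\label{cor.extension}
Let $\pi:\Gamma\to G$ be a surjective homomorphism with finitely generated kernel, where $G$ is infinite and finitely generated. Suppose that $\Gamma$ has a subgroup $G'\times H$ such that $\pi(G')=G$ and $H$ is an infinite finitely generated subgroup of $\ker\pi$. Then $\{x\circ\pi:x\in\Sigma\}$ is sofic for every effective subshift $\Sigma$ on $G$.
\end{corollary}

\begin{proof}
We may assume that $G'$ is generated by finitely many lifts of the elements of $S_G$. Lifting the forbidden walks of $\Sigma$ gives an effective subshift $\Sigma'$ on $G'$ such that $x\in\Sigma$ if and only if $x\circ\pi|_{G'}\in\Sigma'$. By Theorem~\ref{thm.main}, the pullback of $\Sigma'$ is the image of an SFT $Y$ on $G'\times H$ under a letter-to-letter map $\Phi$.

Consider the configurations $y$ on $\Gamma$ that obey the rules of $Y$ on every left coset of $G'\times H$, and such that $\Phi\circ y$ is constant on the cosets of $\ker\pi$. They form an SFT, because $\ker\pi$ is finitely generated. For such a $y$ we have $\Phi\circ y=x\circ\pi$ for some $x\in\A^G$, and restriction to $G'$ shows that $x\in\Sigma$. Conversely, for $x\in\Sigma$ we lift $x\circ\pi$ to $Y$ on each coset separately.
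\end{proof}

Two questions are not settled here. We do not know whether Corollary~\ref{cor.extension} holds for every infinite finitely generated kernel, with no subgroup $G'\times H$. Our proof needs the rows of all grids to be synchronised across $G$. We also do not know which actions can be simulated when $H$ is an arbitrary one-ended group.

\begin{thebibliography}{DRS12}

\bibitem[AlS16]{AlSp}
N.~Alon and J.~Spencer. \emph{The Probabilistic Method}. Wiley, 4th edition, 2016.

\bibitem[ABS17]{ABS}
N.~Aubrun, S.~Barbieri and M.~Sablik. A notion of effectiveness for subshifts on finitely generated groups. \emph{Theoret. Comput. Sci.}, 661:35--55, 2017.

\bibitem[ABT19]{ABT}
N.~Aubrun, S.~Barbieri and S.~Thomass\'e. Realization of aperiodic subshifts and uniform densities in groups. \emph{Groups Geom. Dyn.}, 13:107--129, 2019.

\bibitem[AS09]{AS09}
N.~Aubrun and M.~Sablik. An order on sets of tilings corresponding to an order on languages. In \emph{STACS 2009}, pages 99--110.

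\bibitem[AS13]{AS13}
N.~Aubrun and M.~Sablik. Simulation of effective subshifts by two-dimensional subshifts of finite type. \emph{Acta Appl. Math.}, 126:35--63, 2013. arXiv:1602.06095.

\bibitem[Bar19]{Bar}
S.~Barbieri. A geometric simulation theorem on direct products of finitely generated groups. \emph{Discrete Analysis}, 2019, paper 9.

\bibitem[BB26]{BB}
S.~Barbieri and N.~Bitar. Space-filling groups. arXiv:2611.36593, 2026.

\bibitem[BS19]{BS}
S.~Barbieri and M.~Sablik. A generalization of the simulation theorem for semidirect products. \emph{Ergodic Theory Dynam. Systems}, 39:3185--3206, 2019.

\bibitem[BSS25]{BSS}
S.~Barbieri, M.~Sablik and V.~Salo. Soficity of free extensions of effective subshifts. \emph{Discrete Contin. Dyn. Syst.}, 45(4):1117--1149, 2025.

\bibitem[BaS24]{BaS}
L.~Bartholdi and V.~Salo. Shifts on the lamplighter group. arXiv:2402.14508, 2024.

\bibitem[Coh17]{Coh}
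D.~B.~Cohen. The large scale geometry of strongly aperiodic subshifts of finite type. \emph{Adv. Math.}, 308:599--626, 2017.

\bibitem[DRS12]{DRS}
B.~Durand, A.~Romashchenko and A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.}, 78(3):731--764, 2012.

\bibitem[Hoc09]{Hoc}
M.~Hochman. On the dynamics and recursive properties of multidimensional symbolic systems. \emph{Invent. Math.}, 176(1):131--167, 2009.

\bibitem[Jea15a]{Jea}
E.~Jeandel. Aperiodic subshifts of finite type on groups. arXiv:1501.06831, 2015.

\bibitem[Jea15b]{Jea2}
E.~Jeandel. Translation-like actions and aperiodic subshifts on groups. arXiv:1508.06419, 2015.

\bibitem[Moz89]{Moz}
S.~Mozes. Tilings, substitution systems and dynamical systems generated by them. \emph{J. Analyse Math.}, 53:139--186, 1989.

\bibitem[Sew14]{Sew}
B.~Seward. Burnside's Problem, spanning trees and tilings. \emph{Geom. Topol.}, 18:179--210, 2014.

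\end{thebibliography}

\end{document}
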